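\documentclass[reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\pa}{\partial}
\newcommand{\Ga}{\Gamma}
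\newcommand{\dir}{\boldsymbol{\delta}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}
\title[Large steady solutions to the Boltzmann equation]{Large steady solutions to the Boltzmann equation for a polyatomic gas and the laws of Newton and Fourier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the steady Boltzmann equation between two parallel diffusely reflecting walls, both for a polyatomic gas with $\de\geq2$ internal degrees of freedom and a kernel of hard-sphere type, and for monatomic hard spheres. The temperatures and tangential velocities of the walls are arbitrary. For small Knudsen number $\ep$ we prove that there is exactly one steady state with prescribed mass and bounded total energy. It lies uniformly within $O(\ep)$ of the local Maxwellian given by the compressible Navier--Stokes--Fourier system, and its shear stress and heat flux obey the laws of Newton and Fourier up to $O(\ep^2)$. Earlier results of this kind need the two walls to be nearly in equilibrium with each other. We first control large velocities by a Povzner inequality with a logarithmic weight, then show that every steady state of bounded energy has small entropy production and converges to the fluid solution, and finally deduce uniqueness, the rate and existence.
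\end{abstract}

\subjclass[2020]{35Q20, 76P05, 82C40}
\keywords{Boltzmann equation, polyatomic gas, Couette flow, Fourier's law, hydrodynamic limit, large data}
\maketitle
\tableofcontents

\section{Introduction}
Boltzmann equations with a continuous internal energy variable go back to Borgnakke and Larsen \cite{BL} and to Bourgat, Desvillettes, Le Tallec and Perthame \cite{BDTP}. They are mostly applied to fast and strongly heated flows, whereas the well-posedness theory of Duan and Li \cite{DL} describes a neighbourhood of one global Maxwellian. The simplest way to hold a gas far from equilibrium is to place it between two walls with different temperatures and velocities. When the mean free path is small, the steady state is then expected to be unique and to obey the nonlinear laws of viscosity and heat conduction, however different the walls are. As far as we know, this has been proved only for small differences, even for monatomic hard spheres. We remove the smallness assumption.

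The problem is
\begin{equation}\label{BE}
\ep\, v_1\pa_xf=Q(f,f),\quad 0<x<1,\qquad \int_0^1\!\!\int f\,dz\,dx=1,
\end{equation}
for $f=f(x,z)\geq0$, where $\ep$ is the Knudsen number. For $\de\geq2$ the state of a molecule is $z=(v,I)\in Z=\R^3\times[0,\infty)$, and $dz=I^{\de/2-1}dv\,dI/\Ga(\de/2)$. We also allow $\de=0$, which means $Z=\R^3$, $I=0$ and $dz=dv$. We write
\[
N=3+\de,\qquad |z|^2=|v|^2+2I,\qquad z-a=(v-a,I),\qquad v_\perp=(v_2,v_3).
\]
A vector with vanishing first component is called tangential and is identified with a point of $\R^2$. For two molecules put $V=(v+v_*)/2$ and $\Phi=|v-v_*|^2/4+I+I_*$. They collide into
\[
z'=(V+\sqrt{r_0\Phi}\,\mathbf n,\ r_1\Phi),\qquad z'_*=(V-\sqrt{r_0\Phi}\,\mathbf n,\ r_2\Phi).
\]
Here $\mathbf n$ is uniform on $\mathbb S^2$, and $(r_0,r_1,r_2)$ is independent of it, with density proportional to $r_0^{1/2}(r_1r_2)^{\de/2-1}$ on the simplex $r_0+r_1+r_2=1$. If $\de=0$ then $r_0=1$. With $\EE$ and $\PP$ referring to these parameters,
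\begin{equation}\label{DefQ}
Q(f,f)(z)=\int\Phi^{1/2}\,\EE\,(f'f'_*-ff_*)\,dz_* .
\end{equation}
Up to a constant, this is the operator of \cite{Be,DL} with their exponent $\alpha=1$, written for $f=I^{1-\de/2}F$. For $\de=0$ it is the hard-sphere operator. The measure $dz\,dz_*\,d\PP$ is invariant under exchange of $(z,z_*)$ with $(z',z'_*)$, and the collision invariants are spanned by $1,v,|z|^2$; see \cite{Be,BDTP,CIP}. The Maxwellians are
\[
M_{\rho,u,T}=\frac{\rho}{(2\pi)^{3/2}T^{N/2}}\,e^{-|z-u|^2/2T},\qquad M:=M_{1,0,1}.
\]

The wall $x=i\in\{0,1\}$ has temperature $T_i>0$ and tangential velocity $U_i$, and it reflects diffusely. With $\CM_i=(2\pi/T_i)^{1/2}M_{1,U_i,T_i}$,
\begin{equation}\label{BC}
f(i,z)=j_i\,\CM_i(z)\ \text{ for }(-1)^iv_1>0,\qquad j_i=\int_{(-1)^iv_1<0}|v_1|f(i,z)\,dz .
\end{equation}
By a \emph{steady state} we mean a nonnegative solution of \eqref{BE}, \eqref{BC} which is absolutely continuous in $x$ for almost every $z$ and satisfies
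\begin{equation}\label{class}
\sup_x\int\br z^kf\,(1+\log_+f)\,dz<\infty\quad\text{for all }k,\qquad \br z=(1+|z|^2)^{1/2}.
\end{equation}
No uniformity in $\ep$ is asked in \eqref{class}.

We recall what is known for the polyatomic model. Gamba and Pavi\'c-\v Coli\'c \cite{GP} solved the space homogeneous problem, and Bernhoff \cite{Be} analysed the linearized operator. Duan and Li \cite{DL} constructed global solutions near equilibrium on the torus. Ko and Son \cite{KS} allowed large amplitude under small relative entropy, and Luo and Nie \cite{LN} obtained renormalized solutions. For steady flows, Bernhoff, Brull and Wadbro \cite{BBW} derived from the $H$-theorem necessary conditions for evaporation and condensation in a half-space.

Much more has been done for a monatomic gas; see \cite{BLR} for the general problem of deriving Fourier's law. The closest work is that of Esposito, Lebowitz and Marra \cite{ELM1,ELM2}. Starting from an expansion in $\ep$, they constructed a solution in a slab which converges to the compressible Navier--Stokes--Fourier flow, provided that $T_1-T_0$, $U_1-U_0$ and an external force are small. Duan, Liu, Yang and Zhang \cite{DLYZ} justified the temperature jump correction, again for a small temperature difference. At fixed Knudsen number, see \cite{EGKM} for small temperature variations in bounded domains and \cite{DLY} for Couette flow with small shear rate. For large data, Arkeryd and Nouri \cite{AN1} constructed $L^1$ solutions in a slab, without uniqueness, and in \cite{AN2} they studied a weak form of hydrodynamic behaviour for a truncated collision operator. The Navier--Stokes limits of weak solutions in \cite{BGL,GSR} concern small fluctuations of a global Maxwellian and lead to incompressible equations.

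We now describe the fluid solution. Let $L\phi=\int\Phi^{1/2}M_*\EE(\phi+\phi_*-\phi'-\phi'_*)\,dz_*$, $A_i=v_1v_i$ and $B=\frac12v_1(|z|^2-N-2)$. The Chapman--Enskog viscosity and conductivity are $\mu(T)=\mu_0\sqrt T$ and $\ka(T)=\ka_0\sqrt T$, where
\[
\mu_0=\int A_2(L^{-1}A_2)M\,dz>0,\qquad \ka_0=\int B(L^{-1}B)M\,dz>0 .
\]
The steady Navier--Stokes--Fourier system for a tangential velocity $\bar u$ is
\begin{equation}\label{NSF}
\bar\rho\bar T=\bar P=\text{const},\qquad \pa_x\big(\mu(\bar T)\pa_x\bar u\big)=0,\qquad \pa_x\big(\ka(\bar T)\pa_x\bar T+\mu(\bar T)\bar u\cdot\pa_x\bar u\big)=0,
\end{equation}
with $(\bar u,\bar T)(i)=(U_i,T_i)$ and $\int_0^1\bar\rho\,dx=1$. Its unique solution is classical. In the variable $s\in[0,1]$ with $ds$ proportional to $\bar T^{-1/2}dx$,
\begin{equation}\label{crocco}
\bar u=U_0+s(U_1-U_0),\qquad \bar T=T_0+s(T_1-T_0)+\frac{\mu_0}{2\ka_0}|U_1-U_0|^2s(1-s).
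\end{equation}
Put $\bar M=M_{\bar\rho,\bar u,\bar T}$. Our results are the following.

\begin{theorem}[Existence and uniqueness]\label{thm1}
Let $\de=0$ or $\de\geq2$, and let $T_0,T_1>0$ and the tangential vectors $U_0,U_1$ be arbitrary. For every $e_0>\int_0^1\!\int|z|^2\bar M\,dz\,dx$ there is $\ep_0>0$ such that, for $0<\ep\leq\ep_0$, exactly one steady state satisfies
\begin{equation}\label{energy}
\int_0^1\!\!\int|z|^2f\,dz\,dx\leq e_0 .
\end{equation}
\end{theorem}

\begin{theorem}[Navier--Stokes--Fourier limit]\label{thm2}
Let $f$ be the steady state of Theorem \ref{thm1} and $u(x)$ its mean velocity. As $\ep\to0$, for every $k\geq0$,
\begin{equation}\label{rate}
\sup_{0\leq x\leq1}\int\br z^k|f-\bar M|\,dz=O(\ep).
\end{equation}
Moreover, uniformly in $x$,
\begin{equation}\label{laws}
\int v_1v_\perp f\,dz=-\ep\mu(\bar T)\pa_x\bar u+O(\ep^2),\qquad
\frac12\int v_1|z-u|^2f\,dz=-\ep\ka(\bar T)\pa_x\bar T+O(\ep^2).
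\end{equation}
\end{theorem}

\begin{remark}
For walls at rest, the heat flux is $\frac23\ep\ka_0(T_0^{3/2}-T_1^{3/2})+O(\ep^2)$ for every temperature ratio. Since $e_0$ may be as large as we wish, uniqueness is not restricted to a neighbourhood of $\bar M$. We do not exclude further steady states whose energy tends to infinity as $\ep\to0$. We do not treat other kernels, external forces, or stability in time.
\end{remark}

We use the following notation. Constants $c,C>0$ may depend on $\de$, $e_0$ and the wall data, and a subscript shows further dependence. For a function or measure $g$ on $Z$,
\[
\|g\|_k=\int\br z^k|g|,\qquad |g|_k=\int|v_1|\br z^k|g|,
\]
and $L^1_k$ is the space with norm $\|\cdot\|_k$. For $f\geq0$ with density $\rho$ and mean velocity $u$ we put
\begin{gather*}
m=\int|z-u|f,\qquad j=|f|_0,\qquad X_k=\frac1\rho\iint\Phi^{1/2}\br S^kff_*,\qquad S^2=|z|^2+|z_*|^2,\\
\CQ(f)=\frac{Q(f,f)}\rho,\qquad d=\frac1{4\rho}\iint\Phi^{1/2}\,\EE\,(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*}.
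\end{gather*}

Let us explain the proof. No Maxwellian is available as a reference, and a priori the gas may be extremely hot, cold or fast in places. In the mass variable the equation is invariant under changes of density, temperature and tangential velocity, and we look for estimates with the same invariance. The main one, Lemma \ref{lemom}, is an inequality of Povzner type \cite{Po} with the additional weight $\log(|z|/|v_1|)$. It turns tightness of the mass over a few mean free paths into bounds on all moments. We apply it on an interval where the entropy production is at most its average. There the gas is near some Maxwellian, so the stress and the energy flux are bounded by the square root of the entropy production. These fluxes are constant in $x$, and they bound in turn the total entropy production. Hence all three are $O(\ep)$, and convergence follows by compactness. Uniqueness and the rate come from a linear estimate, proved by a blow-up argument. Existence is obtained last, with the convergence result as the a priori bound in a fixed point argument.

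Several tools are borrowed. The use of entropy production in fluid limits is from \cite{BGL}. Its use for molecules with small $v_1$, together with the momentum flux and a change of space variable, follows \cite{AN1}. The smoothing by the iterated gain term is due to Carleman and Abrahamsson \cite{Ca,Ab}. The splitting of $L$ in polynomially weighted spaces follows \cite{Ar,GMM}, and the last step of Lemma \ref{lelin} is the energy argument for the Milne problem \cite{BCN}.

Section 2 collects properties of the collision operator. Section 3 contains the moment estimates, and Section 4 proves convergence without a rate. Section 5 gives the rate and uniqueness, and Section 6 gives existence.

\section{Properties of operators $Q$ and $L$}
For measures $f,g$ define
\[
\int\psi\,Q_+(f,g)=\iint\Phi^{1/2}\,\EE\psi(z')\,f(dz)g(dz_*),\qquad \nu[f](z)=\int\Phi^{1/2}f(dz_*),
\]
and $Q(f,g)=Q_+(f,g)-\frac12(\nu[f]g+\nu[g]f)$. Both bilinear maps are symmetric and bounded from $L^1_{k+1}\times L^1_{k+1}$ to $L^1_k$. Collisions preserve $S^2=2|V|^2+2\Phi$ and
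\[
w:=\Phi^{1/2}+|V_1|,\qquad\text{where}\quad \max(|v_1|,|v_{*1}|,\Phi^{1/2})\leq w\leq S .
\]

\begin{lemma}\label{lecoll}
\begin{enumerate}
\item[(i)] $\PP(|v_1'|\leq tw)+\PP(|z'|\leq tS)\leq Ct$ for $t>0$, whenever $\Phi>0$.
\item[(ii)] $\varpi_k:=\sup S^{-k}\EE(|z'|^k+|z'_*|^k)$ decreases to $0$ as $k\to\infty$.
\item[(iii)] The $v_1$-marginal of $\br z^k|Q_+(f,g)|$ has a density bounded by $C_k(\|f\|_0\|g\|_k+\|f\|_k\|g\|_0)$.
\item[(iv)] For $f\geq0$, $\nu[f](z)\geq\max(\frac12\rho|z-u|,\frac14m)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\mathbf n_1$ is uniform on $[-1,1]$ and $\EE r_0^{-1/2}<\infty$, the law of $v_1'$ has a density bounded by $C\Phi^{-1/2}$. As $|z'|\leq S$, this gives (iii). It gives the two parts of (i) when $w\leq3\Phi^{1/2}$ and when $S\leq4\Phi^{1/2}$, respectively. In the opposite cases $|v_1'|\geq w/3$ and $|z'|\geq|V|-\Phi^{1/2}\geq S/4$. Since $|z'|^2+|z'_*|^2=S^2$, (i) yields $\varpi_k\leq Ct+2(1-t^2)^{k/2}$ for $0<t<1$, whence (ii). Finally $2\Phi^{1/2}\geq|z-v_*|$, so Jensen's inequality gives $2\nu\geq\rho|z-u|$. Integrating $|z_*-u|\leq2\Phi^{1/2}+|z-u|$ against $f_*$ then gives $m\leq4\nu$.
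\end{proof}

We fix $k_0\geq4$ with $\varpi_{k_0}\leq1/4$. Part (iii) is used as follows. Suppose that $v_1\pa_yh+\nu h=H$ on an interval, that $\nu\geq c$, and that the $v_1$-marginal of $\br z^k|H(y)|$ is at most $b(y)$. Duhamel's formula gives, for $0<\eta\leq1$,
\begin{equation}\label{graz}
\int_{|v_1|\leq\eta}\br z^k|h(y)|\leq\int_{|v_1|\leq\eta}\br z^k|h_{\rm in}|+(\Ga_\eta*b)(y),\qquad \Ga_\eta(y)=\int_0^\eta e^{-c|y|/r}\,\frac{dr}r,
\end{equation}
where $h_{\rm in}$ is the inflow. We have $\int\Ga_\eta=2\eta/c$ and $\Ga_\eta(y)\leq C(1+\log_+\frac1{|y|})e^{-c|y|/2}$.

\begin{lemma}\label{legain}
Let $\varphi$ be bounded and continuous, and let $\dir_z$ be the Dirac mass at $z$. Then
\[
\CK_\varphi(z^1,z^2,z^3)=Q_+\big(\varphi\,Q_+(\dir_{z^1},\dir_{z^2}),\dir_{z^3}\big)
\]
is a continuous map from $Z^3$ to $L^1_0$. If $|A|\leq1$, then $\int_A\CK_1\leq C|A|^{1/N}\br{z^1}\br{z^2}$.
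\end{lemma}
\begin{proof}
For $\de\geq2$, the measure $Q_+(\dir_{z^1},\dir_{z^2})$ has the density
\[
c\,\Phi^{(1-N)/2}\Big(1-\frac{|v-V|^2+I}\Phi\Big)^{\de/2-1}\mathbf 1_{|v-V|^2+I<\Phi}.
\]
It depends continuously on $(z^1,z^2)$ in every $L^1_k$. Its integral over $A$ is at most $\Phi^{1/2}\min(1,C|A|\Phi^{-N/2})\leq C|A|^{1/N}$. Both claims follow.

For $\de=0$, Carleman's representation states that $Q_+(h,\dir_{v^3})(v)$ is $(2\pi|v-v^3|)^{-1}$ times the integral of $h$ over the plane through $v$ orthogonal to $v-v^3$. The measure $Q_+(\dir_{v^1},\dir_{v^2})$ is uniform on the sphere with diameter $[v^1,v^2]$, and its projection on any line has density $1/2$ on an interval. By mollification,
\[
\CK_\varphi(v)=\frac{\bar\varphi}{4\pi|v-v^3|},
\]
where $\bar\varphi$ is the mean of $\varphi$ over the circle in which the plane cuts the sphere, and $\bar\varphi=0$ if there is no such circle. The plane is tangent only for a null set of $v$, and the support is locally uniformly bounded. Vitali's theorem gives continuity, and $\int_A|v-v^3|^{-1}dv\leq C|A|^{2/3}$.
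\end{proof}

We turn to the entropy production.

\begin{lemma}\label{leD}
For $f\geq0$,
\begin{gather}
\|\CQ(f)\|_k\leq2\sqrt{d\,X_{2k}},\label{CS}\\
\frac1\rho\iint\Phi^{1/2}\Big(1+\log\frac w{|v_1|}+\log\frac S{|z|}\Big)ff_*\leq C(j+d).\label{logD}
\end{gather}
In particular $m\leq2X_0\leq C(j+d)$.
\end{lemma}
\begin{proof}
Put $a=f'f'_*$ and $b=ff_*$. The inequality $(a-b)^2\leq\frac12(a+b)(a-b)\log\frac ab$ and Cauchy--Schwarz give \eqref{CS}. For $\phi\geq0$, Young's inequality gives $b\phi\leq(a-b)\log\frac ab+ae^\phi$. Integrating and exchanging the two pairs in the last term, we get
\[
\frac1\rho\iint\Phi^{1/2}\phi\,ff_*\leq4d+X_0\sup\EE\,e^{\phi(z',z'_*)}.
\]
By Lemma \ref{lecoll}(i) the supremum is finite for $\phi=\frac12\log(w/|v_1|)$ and for $\phi=\frac12\log(S/|z|)$. So \eqref{logD} holds with $X_0$ in place of $j$. Splitting $X_0$ according to whether $|v_1|\leq\eta w$, we find $X_0\leq C(X_0+d)/\log\frac1\eta+j/\eta$. A small $\eta$ gives $X_0\leq C(j+d)$. The bound $m\leq2X_0$ is Lemma \ref{lecoll}(iv).
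\end{proof}

For $\varrho,R>0$ and tangential $a$, consider the rescaling
\begin{equation}\label{sym}
\tilde f(v,I)=\varrho^{-1}R^Nf(a+Rv,R^2I).
\end{equation}
It divides each of $m$, $j$, $d$ by $\varrho R$. If $\int v_1f=0$, then $j\leq m$, and there is a unique rescaling after which $f$ has the same $\rho$, $u$ and $m$ as $M$. We call the result \emph{normalized}.

\begin{lemma}\label{lecomp}
Let $f_n\geq0$, $\int v_1f_n=0$ and $d[f_n]\to0$.
\begin{enumerate}
\item[(i)] If the $f_n$ are normalized, then $f_n\to M$ in $L^1_1$.
\item[(ii)] If $c\leq j[f_n]\leq C$, then $|f_n-M_n|_0\to0$ for some Maxwellians $M_n$ which are even in $v_1$.
\item[(iii)] If $\limsup|f_n-M'|_0<|M'|_0$ for some Maxwellian $M'$, then a subsequence of $f_n$ converges in $L^1_1$ to a Maxwellian.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Half of the mass lies in $|z|\leq2m$. For such $z$ and $|z_*|\geq4m$ we have $\Phi^{1/2}\geq|z_*|/4$ and $S/|z|\geq|z_*|/2m$. So \eqref{logD} bounds $\int|z|\log_+|z|\,f_n$, and along a subsequence $\br zf_n$ converges narrowly to a measure $\br zf$. The functions $\nu[f_n]\geq c\br z$ converge locally uniformly to $\nu[f]$, and their differences are uniformly bounded. With $\varphi=1/\nu[f]$, \eqref{CS} therefore gives $f_n-\varphi Q_+(f_n,f_n)\to0$ in $L^1_1$. Inserting this relation into itself,
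\[
f_n-\varphi\iiint\CK_\varphi\,f_n(dz^1)f_n(dz^2)f_n(dz^3)\to0\quad\text{in }L^1_1 .
\]
The map $\CK_\varphi/\prod\br{z^i}$ is bounded and continuous with values in $L^1_0$, so the triple integral converges in norm. Thus $f_n\to f$ in $L^1_1$, and $f'f'_*=ff_*$ a.e.\ by Fatou's lemma. Since $f=\varphi Q_+(f,f)$, the support of $f$ is stable under collisions, so it is all of $Z$. The formulas in the proof of Lemma \ref{legain} then give $f>0$ a.e. Hence $\log f$ is a collision invariant, and $f=M$ by the normalization.

(ii) The normalizing parameters satisfy $c\leq\varrho_nR_n\leq C$, because $j\leq m\leq C(j+d)$. Apply (i) and take $M_n=M_{\varrho_n,a_n,R_n^2}$.

(iii) The hypothesis of (ii) holds for large $n$. If $(a_n,R_n)$ left every compact subset of $\R^2\times(0,\infty)$, then $M_n\to0$ a.e.\ along a subsequence, and Fatou's lemma would give $\liminf|M_n-M'|_0\geq|M'|_0$. So the parameters have a convergent subsequence, and (i) concludes.
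\end{proof}

Next we linearize. Put $\chi=(v_1v_2,v_1v_3,\frac12v_1|z|^2)$. We parametrize the Maxwellians $M_{1/T,u,T}$ with tangential $u$ by
\[
p=\int v_1\chi\,M_{1/T,u,T}=\Big(u,\ \tfrac12|u|^2+\tfrac{N+2}2T\Big)\in\R^3,
\]
and we write $M_p$ for them and $\pa M_p$ for the derivative in $p$. If $\int v_1f=0$, $\int v_1^2f=1$ and $f$ is near some $M_{p_0}$ in $L^1_4$, then
\begin{equation}\label{dec}
f=M_p+g,\qquad p=\int v_1\chi f,\qquad g\in Y:=\Big\{g:\int(v_1,v_1^2,v_1\chi)\,g=0\Big\},
\end{equation}
and $\int\chi f=\int\chi g$. Let $\CL_p=2T\,Q(M_p,\cdot)$ be the derivative of $\CQ$ at $M_p$, and let $\nu_p=T\nu[M_p]$. Then $\nu_p$ is comparable to $\br z$, and $\nu_p\geq|v_1|/2$.

\begin{lemma}\label{leL}
Let $k\geq k_0$.
\begin{enumerate}
\item[(i)] $\CL_p=-\nu_p(1-\CT_1-\CT_2)$, where $\CT_1$ has norm at most $1/2$ on both $L^1(\nu_p\br z^k)$ and $L^2(\nu_p/M_p)$, and $\CT_2$ has finite rank and a bounded, compactly supported kernel.
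\item[(ii)] $\CL_p$ is an isomorphism from $Y\cap L^1_{k+1}$ onto $Y_0=\{H\in L^1_k:\int(1,v,|z|^2)H=0\}$.
\item[(iii)] $-\int g\,\CL_pg/M_p\geq c_p\int\nu_pg^2/M_p$ for $g\in Y\cap L^2(\nu_p/M_p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The operator $\CT=1+\nu_p^{-1}\CL_p$ is symmetric for the product of $L^2(\nu_p/M_p)$. It is given by $\nu_p\CT g=2TQ_+(M_p,g)-TM_p\nu[g]$. Let $\|\cdot\|$ be the norm of $L^1(\nu_p\br z^k)$. Since $M_p=Q_+(M_p,M_p)/\nu[M_p]$, Lemma \ref{legain} and interpolation show that $z\mapsto\CT\dir_z$ is continuous for $\|\cdot\|$. By dominated convergence,
\[
\limsup_{|z|\to\infty}\|\CT\dir_z\|/\|\dir_z\|\leq\varpi_k\leq1/4 .
\]
So for a large ball $\Omega$, the operator $\CT-\mathbf 1_\Omega\CT\mathbf 1_\Omega$ has norm at most $1/3$. Divide $\Omega$ into small cells $\Omega_i$, and let $\mathsf E$ be the orthogonal projection onto the span of the $M_p\mathbf 1_{\Omega_i}$. By the continuity just proved, $\CT_2=\mathsf E\CT\mathsf E$ tends in norm to $\mathbf 1_\Omega\CT\mathbf 1_\Omega$ as the mesh tends to zero. This gives the $L^1$ bound for $\CT_1=\CT-\CT_2$. Since $\CT_1$ is symmetric, Schur's test gives the $L^2$ bound.

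(ii), (iii) By (i), $\CL_p$ is Fredholm of index zero in both settings. If $|\psi|\leq C\br z^k$ annihilates its range, then $\int\psi\CL_p(M_p\psi)=0$, so $\psi$ is a collision invariant. Hence the range is $Y_0$, and the kernel is the five-dimensional space $M_p\,{\rm span}(1,v,|z|^2)$. The matrix of the five functionals defining $Y$ on this space splits, by parity in $v_1$, into two Gram matrices. So $Y$ is a complement of the kernel. This gives (ii), and also (iii) because $1-\CT\geq0$.
\end{proof}

Let $\CV(p)$ be the invertible matrix for which $\dot p=\CV(p)(\Pi,E)$ is the system
\begin{equation}\label{ODE}
\mu_0\dot u=-\sqrt T\,\Pi,\qquad \ka_0\dot T=-\sqrt T\,(E-\Pi\cdot u).
\end{equation}

\begin{lemma}\label{leCE}
Let $k\geq k_0$, and let $p$ range over a compact set.
\begin{enumerate}
\item[(i)] For small $\|g\|_{k+1}$, the map $(p,g)\mapsto\CQ(M_p+g)\in L^1_k$ is smooth with bounded derivatives and vanishes at $g=0$. If in addition $g\in Y$, then $\|g\|_{k+1}\leq C\|\CQ(M_p+g)\|_k$.
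\item[(ii)] There are $\R^3$-valued functions $\psi_p$, with $p\mapsto\br z^{-k_0}\psi_p\in L^\infty$ smooth, such that
\[
\int v_1\psi_p\otimes\pa M_p={\rm Id},\qquad \int\psi_p\,\CL_pg=\CV(p)\int\chi g\quad(g\in Y\cap L^1_{k_0+1}).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from bilinearity and Lemma \ref{leL}(ii). For (ii), let $\psi_p$ represent the functional $H\mapsto\CV(p)\int\chi\,\CL_p^{-1}\mathsf PH$ on $L^1_{k_0}$, where $\mathsf P$ is a fixed projection onto $Y_0$. It remains to show that $\int\chi\,\CL_p^{-1}(v_1\pa M_p\dot p)=\CV(p)^{-1}\dot p$. When $M_p=M$ we have $v_1\pa M_p\dot p=(\dot u_2A_2+\dot u_3A_3+\dot TB)M$. Since $L$ commutes with rotations and reflections, the integral equals $-(\mu_0\dot u,\ka_0\dot T)$, as required. The general case follows by \eqref{sym} with $(\varrho,a,R)=(1/T,u,\sqrt T)$.
\end{proof}

\section{Moment estimates}
In this section and the next, $f$ denotes a sequence of steady states with $\ep\to0$ which satisfy \eqref{energy} for some $e_0$. The wall data may vary along the sequence, provided that they converge, with positive limiting temperatures. We omit the index of the sequence.

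The conservation laws and \eqref{BC} show that $\int v_1f=0$, and that
\[
P=\int v_1^2f>0,\qquad \CF=(\Pi,E)=\int\chi f
\]
do not depend on $x$. In the mass variable $y=\ep^{-1}\int_0^x\rho$, the equation reads
\begin{equation}\label{BEy}
v_1\pa_yf=\CQ(f),\qquad 0<y<\ell:=1/\ep .
\end{equation}
It is invariant under \eqref{sym}. \emph{We divide $f$ by $P$, so that from now on $\int v_1^2f=1$.} Condition \eqref{energy} becomes
\begin{equation}\label{energyy}
\int_0^\ell\frac1\rho\int|z|^2f\,dz\,dy\leq e_0\ell .
\end{equation}
The total entropy production is $\si=\int_0^\ell d\,dy$.

\begin{lemma}\label{lewall}
We have $\si\leq C|\CF|\leq C$, $c\leq j(0),j(\ell)\leq C$, and
\begin{equation}\label{osc}
|f(y)-f(y')|_0\leq C\Big|\int_y^{y'}\big(\sqrt{jd}+d\big)\Big|,\qquad \sup j\leq C(1+\ell\si).
\end{equation}
\end{lemma}
\begin{proof}
The emitted molecules contribute at least $cj_i$ to $\int v_1^2f=1$, so $j_i\leq C$. Evaluating $E$ at the two walls gives $-Cj_1\leq E\leq Cj_0$. Hence $|f|_2\leq C$ at both walls, and $|\Pi|\leq C$. Also $1\leq j\,|f|_2$ there, by Cauchy--Schwarz.

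By \eqref{class}, $\nu[f]f|\log f|$ is integrable in $(x,z)$. Multiplying \eqref{BE} by $\min(n,\log_\pm f)$ and letting $n\to\infty$, we see that $Q_+(f,f)|\log f|$ is integrable too. So the $H$-theorem holds, that is, $\si$ is the decrease of $\int v_1f\log f$ across the slab. Jensen's inequality and \eqref{BC} give $(-1)^i\int v_1f\log(f/\CM_i)\leq0$ at wall $i$. Therefore
\[
\si\leq\frac{E-U_1\cdot\Pi}{T_1}-\frac{E-U_0\cdot\Pi}{T_0}.
\]
The first bound in \eqref{osc} follows from \eqref{BEy} and Lemma \ref{leD}. It gives $\sup j\leq C+C\sqrt{\ell\si\sup j}$, hence the second.
\end{proof}

Fix $k\geq k_0$. With a small $\theta=\theta_k>0$ chosen below, define
\begin{gather*}
\la(z)=|z|^k\log\frac{|z|}{|v_1|},\qquad \Psi=|z|^k+\theta\la,\qquad \Lambda=|z|^k\log\frac w{|v_1|}+|z_*|^k\log\frac w{|v_{*1}|}\geq0,\\
\phi(y)=\int v_1\Psi f,\qquad G(y)=\int|v_1||z|^kf,\qquad W(y)=\frac1\rho\iint\Phi^{1/2}(S^k+\Lambda)ff_* .
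\end{gather*}
The next lemma uses only \eqref{class}, \eqref{BEy} and $\int v_1f=0$.

\begin{lemma}\label{lemom}
There is $\eta_k>0$ with the following property. Let $J=[y_0,y_1]$ have length at least one, let $K>0$, and assume that
\begin{equation}\label{tight}
\int_{J'}\frac1\rho\int_{|z|>K}f\,dz\,dy\leq\eta_k\quad\text{for every unit interval }J'\subset J.
\end{equation}
Then for every such $J'$,
\[
\sup_{J'}G+\int_{J'}W\leq C_kK^k\sup_Jj+C_ke^{-c_k\,{\rm dist}(J',\pa J)}\big(\phi(y_0)_++\phi(y_1)_-\big).
\]
\end{lemma}
\begin{proof}
Constants in this proof depend on $k$. Write $\Delta\psi=\psi'+\psi'_*-\psi-\psi_*$. For each of the four molecules of a collision, split
\[
\la(z)=|z|^k\log\frac w{|v_1|}+|z|^k\log\frac{|z|}S+|z|^k\log\frac Sw .
\]
For the two outgoing molecules, the first term has mean at most $CS^k$, by Lemma \ref{lecoll}(i). The second term is $O(S^k)$. All four molecules satisfy $|z-V|^2\leq2\Phi$, so their third terms differ by at most $CS^{k-1}w\log(S/w)\leq CS^k$. Hence
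\begin{equation}\label{dlam}
\EE\Delta\la\leq CS^k-\Lambda,\qquad |\la-\la_*|\leq CS^k+\Lambda .
\end{equation}
The splitting also shows that $\Psi Q_+(f,f)/\rho$ is integrable in $(y,z)$. By the equation, so is the corresponding loss term. Thus $\phi$ is absolutely continuous and $W$ is integrable.

Define $\beta\in(0,1)$ by $(1-\beta^2)^{k/2}=1/2$, and call a pair comparable if $\min(|z|,|z_*|)\geq\beta S$. Since $\varpi_k\leq1/4$, we have $\EE\Delta|z|^k\leq-\frac14S^k+\frac12S^k\mathbf 1_{\rm comp}$. We choose $\theta$ so small that
\[
\EE\Delta\Psi\leq-\tfrac18S^k-\theta\Lambda+\tfrac12S^k\mathbf 1_{\rm comp}.
\]
Define $\eta$ by $\theta\beta^k\log\frac1\eta=1$. For a comparable pair with $|v_1|\leq\eta w$ we have $S^k\leq\theta\Lambda$. For one with $|v_1|>\eta w$ we have
\[
\Phi^{1/2}S^k\leq C|v_1|\min(|z|,|z_*|)^k\leq C|v_1|\big(|z|^k\mathbf 1_{|z_*|>K}+K^k\big).
\]
Since $\phi'=\frac1{2\rho}\iint\Phi^{1/2}\EE\Delta\Psi\,ff_*$, we obtain
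\begin{equation}\label{phiODE}
\phi'\leq-cW+\frac{CG}\rho\int_{|z|>K}f+CK^kj .
\end{equation}
Because $\int v_1f=0$, we may write $\phi=\frac1{2\rho}\iint(v_1-v_{*1})(\Psi-\Psi_*)ff_*$ for a.e.\ $y$. Then \eqref{dlam} gives
\begin{equation}\label{phiW}
|\phi|\leq CW .
\end{equation}
Moreover $G\leq2W$ by Lemma \ref{lecoll}(iv), and $|G'|\leq2W$ by \eqref{BEy}. So $\sup_{J'}G\leq4\int_{J'}W$ on every unit interval.

Multiply \eqref{phiODE} by $\zeta(y)=e^{-c_k|y-y_*|}$, where $y_*\in J$, and integrate over $J$. For small $c_k$, the term $\int\zeta'\phi$ is absorbed by \eqref{phiW}. Covering $J$ by unit intervals and using \eqref{tight}, the term containing $G$ is at most $C\eta_k\int\zeta W$, and it is absorbed for small $\eta_k$. The resulting bound for $\int\zeta W$ proves the lemma.
\end{proof}

\begin{lemma}\label{leloc}
Let $k\geq k_0$ and let $\ell$ be large, depending on $k$. Let $a$ be tangential with $|a|\leq\ell$, and let $G_a,W_a$ be $G,W$ computed for $f(y,v+a,I)$. Suppose that this translate satisfies \eqref{tight} on an interval $J$ of length at least $\ell^{1/4}$, and put $\bar j=\sup_Jj$. Then $K\bar j\geq c_k$, and
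\[
\sup_{J'}G_a+\int_{J'}W_a\leq C_kK^k\bar j
\]
for all unit intervals $J'\subset J$ at distance at least $\ell^{1/5}$ from $\pa J$.
\end{lemma}
\begin{proof}
By \eqref{energyy}, the translate satisfies \eqref{tight} on all of $[0,\ell]$ with $2\ell$ in place of $K$. Only the emitted molecules can make $\phi(0)$ positive or $\phi(\ell)$ negative, and $j\leq C\ell$. So Lemma \ref{lemom} bounds the integral of $W_a$ over any unit interval by a power of $\ell$. By \eqref{phiW} we can move each end of $J$ inwards by at most one, to a point where $|\phi|$ is bounded by a power of $\ell$. A second use of Lemma \ref{lemom} gives the stated bound, up to an additional term $C_k\exp(-c_k\ell^{1/5})$. H\"older's inequality gives $1=(\int v_1^2f)^k\leq j^{k-1}G_a$. As $\bar j\leq C\ell$, this forces $K\bar j\geq c_k$. Then $K^k\bar j\geq c_k\ell^{1-k}$, and the additional term is negligible.
\end{proof}

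\section{Hydrodynamic limit}
\begin{proposition}\label{prsi}
$\si+|\CF|\leq C\ep$.
\end{proposition}
\begin{proof}
Divide $[0,\ell]$ into equal intervals of length between $\ell^{1/4}$ and $2\ell^{1/4}$. One of them, $J$, satisfies
\begin{equation}\label{typ}
\int_Jd\leq3|J|\si/\ell,\qquad \int_J\frac1\rho\int|z|^2f\leq3e_0|J| .
\end{equation}
Lemma \ref{leloc} with $a=0$ and $K=C\ell^{1/8}$ gives $\bar j=\sup_Jj\geq c\ell^{-1/8}$. By \eqref{osc},
\begin{equation}\label{oscJ}
\sup_{y,y'\in J}|f(y)-f(y')|_0\leq C\big(\ell^{-1/4}\bar j^{1/2}+\ell^{-3/4}\big)=o(\bar j).
\end{equation}
Choose $y_*\in J$ with $d(y_*)\leq3\si/\ell=o(\bar j)$. Let $(\varrho,a,R)$ normalize $f(y_*)$, and apply this rescaling at all $y$. By \eqref{oscJ} and Lemma \ref{leD}, $\varrho R$ is comparable to $\bar j$. Lemma \ref{lecomp}(i) and \eqref{oscJ} now give
\[
\sup_J|\tilde f-M|_0\to0,\qquad \int_J\tilde d\leq C\ell^{-5/8}.
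\]
The part of $J$ where $\tilde d>\ell^{-1/4}$ has measure $o(1)$. On the rest of $J$, $\tilde f\to M$ in $L^1_1$ uniformly, by Lemma \ref{lecomp}(iii).

This has two consequences. First, $\rho^{-1}\int|z|^2f\geq c(|a|^2+R^2)$ on most of $J$, so $|a|+R\leq C$ by \eqref{typ}. Second, Lemma \ref{leloc} applies with this $a$, with $k=2k_0$, and with $K$ a large fixed multiple of $R$. It gives $R\bar j\geq c$, hence $\bar j\geq c$. Together with $X_0\leq C(j+d)$, it also shows that $\tilde X_{2k_0}$ has bounded average on the middle half of $J$.

We can therefore choose $y\in J$ with $\tilde d(y)\leq C\si/\ell$ and $\tilde X_{2k_0}(y)\leq C$. At this point $\|\tilde f\|_{2k_0+1}\leq C$ by Lemma \ref{lecoll}(iv), so $\tilde f(y)\to M$ in $L^1_{k_0+1}$. In particular $\varrho R^2=1/\int v_1^2\tilde f\to1$. Apply \eqref{dec}, Lemma \ref{leCE}(i) and \eqref{CS} to $\varrho R^2\tilde f(y)$. The fluxes of $\tilde f$ then satisfy $|\tilde\Pi|+|\tilde E|\leq C\sqrt{\si/\ell}$. Since $\Pi=\varrho R^2\tilde\Pi$ and $E=\varrho R^3\tilde E+a\cdot\Pi$, Lemma \ref{lewall} gives
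\[
\si\leq C|\CF|\leq C\sqrt{\si/\ell}.\qedhere
\]
\end{proof}

Let $t=y/\ell\in[0,1]$. Along a solution of \eqref{ODE}, both $u$ and $\ka_0T+\mu_0|u|^2/2$ are affine functions of $\int_0^t\sqrt T$. Hence exactly one solution $\bar p(t)$ takes the values $(U_i,T_i)$ at $t=i$. It is \eqref{crocco}, with the constants
\begin{equation}\label{Fbar}
\bar\CF=-\Big(\int_0^1\bar T^{-1/2}ds\Big)\Big(\mu_0(U_1-U_0),\ \ka_0(T_1-T_0)+\frac{\mu_0}2\big(|U_1|^2-|U_0|^2\big)\Big).
\end{equation}
With $\bar P=\int_0^1\bar T\,dt$ and $dx=\bar T\,dt/\bar P$, it solves \eqref{NSF}, and $\bar M=\bar PM_{\bar p}$. If the wall data vary, these objects refer to their limits.

\begin{proposition}\label{prlim}
$\ell\CF\to\bar\CF$, and $\sup_t\|f-M_{\bar p}\|_k\to0$ for every $k$. In the original variables, $\sup_x\|f-\bar M\|_k\to0$.
\end{proposition}
\begin{proof}
The limit is unique, so we may pass to subsequences freely. By Proposition \ref{prsi}, $\omega_\ep=\ell\sqrt d$ is bounded in $L^2(dt)$. We assume that $\omega_\ep\rightharpoonup\omega$ and $\ell\CF\to\CF_\infty$. From \eqref{osc} we get $j\leq C$ and
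\begin{equation}\label{equi}
|f(t)-f(t')|_0\leq C\Big|\int_t^{t'}\omega_\ep\Big|+C\ep\leq C|t-t'|^{1/2}+C\ep .
\end{equation}
The set $\mathsf B=\{d>\sqrt\ep\}$ has $y$-measure $O(\sqrt\ep)$.

\emph{Step 1. Compactness.} Apply Lemma \ref{lecomp}(ii) at a point $y\leq1$ outside $\mathsf B$, and use \eqref{equi}. Then $f(0)$ is within $o(1)$, in the norm $|\cdot|_0$, of a Maxwellian which is even in $v_1$. Comparing with \eqref{BC} on $v_1>0$, and arguing likewise at the other wall, we get
\begin{equation}\label{noslip}
|f-j_i\CM_i|_0\to0\quad\text{at }t=i.
\end{equation}
Suppose that $|f(t_1)-\sM(t_1)|_0\to0$ for some Maxwellian $\sM(t_1)$. By \eqref{equi}, Lemma \ref{lecomp}(iii) and the Arzel\`a--Ascoli argument, a subsequence converges in $|\cdot|_0$ to Maxwellians $\sM(t)$, uniformly for
\begin{equation}\label{step}
|t-t_1|\leq c\,|\sM(t_1)|_0^2 .
\end{equation}
The parameters of $\sM(t)$ are absolutely continuous, by \eqref{equi}. Starting from \eqref{noslip}, we obtain such a limit on an interval $[0,t_1]$.

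\emph{Step 2. The limit equation.} Assume convergence on $[0,t_1]$. Outside $\mathsf B$ we have $\|f-\sM\|_1\to0$ uniformly, by Lemma \ref{lecomp}(iii). So \eqref{tight} holds on $[0,\ell t_1]$ with $K$ depending only on $k$ and $\sM$. By Lemma \ref{leloc}, on compact subintervals of $(0,t_1)$ the quantities $\sup|f|_k$ and $\int X_k\,dt$ are bounded for each $k$. By interpolation, $|f-\sM|_k\to0$ there, and $\|f-\sM\|_k\to0$ in measure. In particular $\int v_1^2\sM=1$, so $\sM(t)=M_{p(t)}$ for some $p(t)$. Since $X_k^2\leq X_0X_{2k}\leq C(1+d)X_{2k}$, the $X_k$ are equi-integrable in $t$, and they converge in $L^1_{\rm loc}$ to those of $\sM$.

Fix $t_0\in(0,t_1)$ and put $p_0=p(t_0)$. Lemma \ref{leCE} and \eqref{CS} give
\[
\Big|\ell\int\psi_{p_0}\CQ(f)-\CV(p_0)\,\ell\CF\Big|\leq C\min\big(1,\|f-M_{p_0}\|_{k_0+1}\big)\big(1+\omega_\ep X_{2k_0}^{1/2}\big).
\]
Indeed, when the norm is small we have $\|\CQ(f)-\CL_{p_0}g\|_{k_0}\leq C\|f-M_{p_0}\|_{k_0+1}\|\CQ(f)\|_{k_0}$, with $g$ as in \eqref{dec}. Otherwise we bound the two terms on the left separately. The first of them is $\frac d{dt}\int v_1\psi_{p_0}f$, and the factor multiplying $\omega_\ep$ on the right converges strongly in $L^2_{\rm loc}$. Integrating and passing to the limit,
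\[
\Big|\int v_1\psi_{p_0}\big(M_{p(t_0+r)}-M_{p_0}\big)-r\,\CV(p_0)\CF_\infty\Big|\leq C\int_{t_0}^{t_0+r}|p(t)-p_0|\,(1+\omega)\,dt .
\]
For a.e.\ $t_0$ the right side is $o(r)$. Hence $\dot p=\CV(p)\CF_\infty$.

System \eqref{ODE} is linear in $(u,\sqrt T)$. So $T$ has an upper bound independent of $t_1$, and $|\sM(t_1)|_0=(2/\pi T)^{1/2}\geq c$. After finitely many steps \eqref{step} we reach $t_1=1$. By \eqref{noslip}, $p=\bar p$ and $\CF_\infty=\bar\CF$. Lemma \ref{lemom} now applies on $[0,\ell]$ with $K$ fixed, and therefore
\begin{equation}\label{fluxconv}
\sup_t|f-M_{\bar p}|_k\to0\quad\text{for every }k.
\end{equation}

\emph{Step 3. Molecules with small $v_1$.} By \eqref{fluxconv}, $\int_{|v_1|\geq1}f\geq c$ everywhere. If $\rho\geq4j$, half of the mass has $|v_1|\leq2j/\rho\leq1/2$. Pairing these two populations in \eqref{logD} gives $\log_+\rho\leq C(1+d)$.

In the variable $\xi$ with $d\xi=dy/\rho$, the equation is $v_1\pa_\xi f+\nu[f]f=Q_+(f,f)$, and $\nu[f]\geq j/4\geq c$. By \eqref{graz},
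\[
\int_{|v_1|\leq\eta}\br z^kf\leq C_k\eta+C_k\,(\Ga_\eta*\rho)\,\sup\|f\|_k .
\]
Outside $\mathsf B$ the density is bounded, so this region contributes at most $C\eta$ to the convolution. On $\mathsf B$ use $\rho\log_+\frac1{|\xi|}\leq2\rho\log_+\rho+2|\xi|^{-1/2}$. Since
\[
\int_{\mathsf B}(1+\rho+\rho\log_+\rho)\,d\xi\leq C\int_{\mathsf B}(1+d)\,dy\to0,
\]
we find $\Ga_\eta*\rho\leq C\eta+o(1)$ uniformly. The region $|v_1|\geq\eta$ is controlled by \eqref{fluxconv}, and $\sup\|f\|_k$ is finite by \eqref{class}. A fixed small $\eta$ shows that it is bounded along the sequence. Letting $\eta\to0$ then gives $\sup_t\|f-M_{\bar p}\|_k\to0$.

Finally, the original solution is $Pf$, where
\begin{equation}\label{back}
P=\int_0^1\frac{dt}\rho,\qquad x(t)=\frac1P\int_0^t\frac{dt'}\rho .
\end{equation}
As $1/\rho\to\bar T$ uniformly, the last assertion follows.
\end{proof}

\section{Convergence rate and uniqueness}
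The wall data are now fixed. We work in the variable $y$, so that $\bar p=\bar p(y/\ell)$ and $\bar p'=O(\ep)$. Let $[g]_k$ be the supremum of $\int_{J'}\|g\|_k\,dy$ over unit intervals $J'$, and define $[q]$ likewise for vectors $q$.

\begin{lemma}\label{lelin}
Let $k\geq k_0$ and let $\ell$ be large, depending on $k$. Let $q:[0,\ell]\to\R^3$ be absolutely continuous and $\ga\in L^1(0,\ell;Y\cap L^1_{k+1})$. Suppose that
\[
v_1\pa M_{\bar p}\,q'+v_1\pa_y\ga=\CL_{\bar p}\ga+H,\qquad \int\chi\ga=\mathcal G=\text{\rm const},
\]
and that $\pa M_{\bar p}\,q+\ga=c_iM_{\bar p}+H_i$ for $y=i\ell$, $(-1)^iv_1>0$, with constants $c_i$. Then
\[
[\ga]_{k+1}+[q']+\sup_y|\ga|_k+\sum_i\big(|q(i\ell)|+|c_i|\big)\leq C_k\mathcal R,\qquad \mathcal R:=[H]_k+|\mathcal G|+\sum_i|H_i|_k .
\]
\end{lemma}
\begin{proof}
Testing with $\chi$ gives $q'=\int\chi(\CL_{\bar p}\ga+H)$, which bounds $[q']$ by $C([\ga]_{k+1}+\mathcal R)$. The equation gives the same bound for $\sup|\ga|_k$. The boundary conditions then give it for $q(i\ell)$ and $c_i$, because $M_p$ and the components of $\pa M_p$ are linearly independent on a half-space. So it suffices to exclude a sequence with $\ell\to\infty$, $\mathcal R\to0$ and $[\ga]_{k+1}=1$.

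Take a unit interval where the last supremum is attained. If its distance from the walls tends to infinity, we translate it to the origin and put $\mathbb J=\R$, $q_*=q(0)$. Otherwise, after extraction and a reflection, it stays within a bounded distance of $y=0$, and we put $\mathbb J=[0,\infty)$, $q_*=0$. We may assume that $\bar p(0)\to p$, and we drop the index $p$ from $\CL$ and $\nu$. The functions $h=\pa M_p(q-q_*)+\ga$ grow at most linearly, in the sense that $|h(y)|_k+\int_y^{y+1}\|h\|_{k+1}\leq C(1+|y|)$. After a cutoff at a distance tending to infinity, they solve on $\mathbb J$
\begin{equation}\label{heq}
v_1\pa_yh=\CL h+\tilde H,
\end{equation}
where $\tilde H$ grows at most linearly and tends to zero in $L^1_{\rm loc}(\mathbb J;L^1_k)$. On the half-line the inflow converges in $|\cdot|_k$ to $c_*M_p$, for some constant $c_*$.

\emph{Compactness.} For small $a>0$, let $\CX_1$ and $\CX_2\subset\CX_1$ be the spaces with norms
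\[
\iint e^{-2a|y|}\nu\br z^k|h|\,dz\,dy,\qquad \Big(\iint e^{-2a|y|}\nu\,h^2/M_p\,dz\,dy\Big)^{1/2}.
\]
Let $\mathcal Ug$ be the solution of $v_1\pa_yh+\nu h=\nu g$ with zero inflow. For each $z$, $\mathcal U$ is the convolution with an exponential probability density of rate $\nu/|v_1|\geq1/2$. So its norm on both spaces is at most $1+O(a)$, and $\mathcal U\CT_1$ is a contraction on both, by Lemma \ref{leL}(i). Thus
\begin{equation}\label{hfix}
h=(1-\mathcal U\CT_1)^{-1}\big(\mathcal U\CT_2h+h_b\big)+o(1)\quad\text{in }\CX_1,
\end{equation}
where $h_b=c_*M_pe^{-\nu y/v_1}\mathbf 1_{v_1>0}\in\CX_2$ on the half-line and $h_b=0$ on the line.

The term $\CT_2h$ is determined by finitely many averages of $h$ against bounded, compactly supported functions of $z$. Their parts over $|v_1|\geq\eta$ are bounded in $W^{1,1}_{\rm loc}$. By \eqref{graz}, their parts over $|v_1|\leq\eta$ are at most $C\eta+C\Ga_\eta*\|h\|_1$, up to a term which tends to zero in $L^1_{\rm loc}$. So the averages are compact in $L^1_{\rm loc}$, and by \eqref{hfix} a subsequence of $h$ converges in $\CX_1$.

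The limit, again written $h=\pa M_p\,q+\ga$, solves \eqref{heq} with $\tilde H=0$. It satisfies $\ga\in Y$, $\int\chi\ga=0$ and $\ga\not\equiv0$. By \eqref{graz}, $\|h\|_0\leq|h|_0+C+C\Ga_1*\|h\|_1$, so $e^{-a|y|}\|h\|_0\in L^2(\mathbb J)$. Hence $\CT_2h\in\CX_2$, and $h\in\CX_2$ by \eqref{hfix}.

\emph{The limit is trivial.} Put $\mathcal H(y)=\int v_1h^2/M_p$. The components of $\pa M_p/M_p$ lie in the span of $1,v_2,v_3,|z|^2$, and $\int(v_1,\chi)\ga=0$. Therefore $\mathcal H=\int v_1\ga^2/M_p$. By Lemma \ref{leL}(iii),
\[
\mathcal H'=2\int\ga\,\CL\ga/M_p\leq-c\int\nu\ga^2/M_p\leq-c'|\mathcal H| .
\]
We choose $2a<c'$. Since $e^{-2a|y|}\mathcal H$ is integrable, $\mathcal H$ is nowhere negative, and on the whole line it is nowhere positive either. On the half-line, the inflow $c_*M_p$, the relation $\int v_1h=0$ and Cauchy--Schwarz give $\mathcal H(0)\leq0$. In both cases $\mathcal H\equiv0$, so $\ga\equiv0$, a contradiction.
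\end{proof}

We also need the stability of the fluid problem.

\begin{lemma}\label{leode}
For $n=1,2$, let $(p_n,\mathcal G_n)$ be sufficiently close to $(\bar p,\bar\CF)$, uniformly in $t\in[0,1]$, and let
\[
p_n(t)=\bar p(0)+\int_0^t\CV(p_n)\mathcal G_n\,dt'+r_n(t).
\]
Then $\sup|p_1-p_2|+|\mathcal G_1-\mathcal G_2|\leq C\big(\sup|r_1-r_2|+|p_1(1)-p_2(1)|\big)$.
\end{lemma}
\begin{proof}
Consider the map $(\Pi,E)\mapsto p(1)$ defined by \eqref{ODE} with $p(0)=\bar p(0)$. Formula \eqref{Fbar} provides a smooth right inverse, so its differential at $\bar\CF$ is invertible. With Gronwall's lemma, this gives the estimate for the equation linearized at $(\bar p,\bar\CF)$. The linearization error is a small multiple of the left side.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take any sequence of steady states satisfying \eqref{energy} with $\ep\to0$, and fix $k\geq k_0$. By Proposition \ref{prlim} we can write $f=M_p+g$ as in \eqref{dec}, with $p-\bar p$ and $\|g\|_{k+1}$ uniformly $o(1)$. Then
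\begin{equation}\label{pg}
v_1\pa M_p\,p'+v_1\pa_yg=\CQ(M_p+g),\qquad p'=\int\chi\,\CQ(M_p+g).
\end{equation}
Apply Lemma \ref{lelin} to $q=p-\bar p$ and $\ga=g$. We have
\[
\|H\|_k\leq o(1)\big(\|g\|_{k+1}+|q'|\big)+C\ep,\qquad |H_i|_k\leq C|q(i\ell)|^2,\qquad |\mathcal G|=|\CF|\leq C\ep .
\]
Absorbing the small terms, we get
\begin{equation}\label{geps}
[g]_{k+1}+\sup|g|_k+\sum_i|(p-\bar p)(i\ell)|\leq C\ep .
\end{equation}
Testing \eqref{pg} with $\psi_p$ gives the exact identity
\begin{equation}\label{normal}
\frac d{dy}\Big(p+\int v_1\psi_pg\Big)=\CV(p)\CF+\mathcal S(p,g),
\end{equation}
where
\[
\mathcal S(p,g)=\int\psi_p\big(\CQ(M_p+g)-\CL_pg\big)+\int v_1(\pa\psi_p\,p')\,g
\]
and $p'$ is given by \eqref{pg}. The map $\mathcal S$ is smooth and vanishes to second order at $g=0$. By Lemma \ref{leCE}(i) and \eqref{CS}, $|\mathcal S|\leq C\|g\|_{k+1}^2\leq Cd$, so $\int_0^\ell|\mathcal S|\,dy\leq C\ep$. Hence $(p,\ell\CF)$ satisfies the equation of Lemma \ref{leode} with $r=O(\ep)$. Comparing it with $(\bar p,\bar\CF)$, we obtain
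\begin{equation}\label{peps}
\sup|p-\bar p|+|\ell\CF-\bar\CF|\leq C\ep .
\end{equation}

The function $h=f-M_{\bar p}$ therefore satisfies $\sup|h|_k\leq C\ep$, its inflow is $O(\ep)M_{\bar p}$, and
\[
v_1\pa_yh+\frac{\nu[f]}\rho h=\frac1\rho\big(Q_+(f+M_{\bar p},h)-\nu[h]M_{\bar p}\big)-v_1\pa_yM_{\bar p}.
\]
By \eqref{graz}, $\sup\|h\|_k\leq C\ep/\eta+C\eta(\ep+\sup\|h\|_k)$. A small $\eta$ gives $\sup\|h\|_k\leq C\ep$. By \eqref{back}, $P$ and $x(t)$ differ from their limits by $O(\ep)$, which proves \eqref{rate}. In the original variables the two integrals in \eqref{laws} equal $P\Pi$ and $P(E-\Pi\cdot u)$. So \eqref{laws} follows from \eqref{peps} and \eqref{ODE}.
\end{proof}

\begin{proof}[Proof of uniqueness in Theorem \ref{thm1}]
Suppose that, along a sequence $\ep\to0$, there are two distinct steady states satisfying \eqref{energy}. Write them as $M_{p_n}+g_n$, with fluxes $\CF_n$, $n=1,2$. Put $k=k_0$ and
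\[
q=p_1-p_2,\qquad \ga=g_1-g_2,\qquad D=\sup|q|+\ell\,|\CF_1-\CF_2| .
\]
Subtract the two equations \eqref{pg}. Since $\CQ(M_p)=0$ for all $p$ and $|p_2'|\leq C\|g_2\|_{k+1}$, Lemma \ref{lelin} applies with
\[
\|H\|_k\leq o(1)\big(\|\ga\|_{k+1}+|q'|\big)+C|q|\,\|g_2\|_{k+1},\qquad |H_i|_k\leq o(1)\,|q(i\ell)| .
\]
Using \eqref{geps} for $g_2$, we find
\begin{equation}\label{gaD}
[\ga]_{k+1}+\sup|\ga|_k+|q(0)|+|q(\ell)|\leq C\ep D .
\end{equation}
As $\mathcal S$ vanishes to second order,
\[
\int_0^\ell|\mathcal S(p_1,g_1)-\mathcal S(p_2,g_2)|\,dy\leq o(1)\,\ell\,\big([\ga]_{k+1}+[g_2]_{k+1}D\big)=o(1)D .
\]
Now \eqref{normal} and Lemma \ref{leode} give $D\leq o(1)D$. So $D=0$ for small $\ep$, and $\ga=0$ by \eqref{gaD}. By \eqref{back} the two steady states coincide.
\end{proof}

\section{Existence}
We complete the proof of Theorem \ref{thm1}. For $\tau\in[0,1]$ consider the wall data $(\tau U_i,1+\tau(T_i-1))$. Let $\CM_i^\tau$ and $\bar M^\tau$ be the corresponding wall and fluid Maxwellians, so that $\bar M^0=M$. For a family $g(x)$ of nonnegative measures, put
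\[
\CN(g)=\sup_x\Big(\|g(x)\|_2+\frac1{m[g(x)]}\Big),
\]
and fix $K>\max_\tau\CN(\bar M^\tau)$. Let $\tau(g)$ and $\theta(g)$ be continuous nonincreasing functions of $\CN(g)$ such that
\[
\tau=1\ \text{if }\CN\leq K,\qquad \tau=0\ \text{if }\CN\geq2K,\qquad \theta=1\ \text{if }\CN\leq2K,\qquad \theta=0\ \text{if }\CN\geq3K .
\]

\begin{proposition}\label{prex}
For every $\ep>0$ there is a steady state $g$ for the wall data with parameter $\tau(g)$, such that $\CN(g)\leq3K$.
\end{proposition}
\begin{proof}
Constants in this proof may depend on $\ep$ and $K$.

\emph{Step 1. A fixed point.} Let $g$ be narrowly continuous in $x$, with $\CN(g)\leq3K$. Then $\rho\geq c$ and $|u|\leq C$, so $c\br z\leq\nu[g]\leq C\br z$. Define $f=\mathcal Ag$ by Duhamel's formula for
\[
\ep v_1\pa_xf+\nu[g]f=Q_+(g,g),
\]
with inflow $j_i\CM_i^{\tau(g)}$, where $j_i$ is computed from $g$ as in \eqref{BC}. By Lemma \ref{lecoll}(iii) and \eqref{graz},
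\begin{equation}\label{ex1}
\int_{|v_1|\leq\eta}\br z^kf(x)\leq C_k\eta\,\big(1+\sup_x\|g\|_k\big).
\end{equation}
Let $|z|\geq|z_*|$. Then $\Phi^{1/2}\EE\br{z'}^k$ is at most $2\varpi_k\br z^{k+1}$ if $|z|\geq C_k\br{z_*}$, and at most $C_k\br z^k\br{z_*}$ otherwise. By interpolation, $\|Q_+(g,g)\|_k\leq C\varpi_k\|g\|_{k+1}+C_k$ with $C$ independent of $k$. Therefore
\begin{equation}\label{ex2}
\sup_x|f|_k+\int_0^1\|f\|_{k+1}dx\leq C\varpi_k\int_0^1\|g\|_{k+1}dx+C_k .
\end{equation}
The measure $Q_+(g,g)$ has mass at least $c$, bounded first moment and bounded $v_1$-marginal. So a fixed amount of it lies in a fixed compact subset of $\{v_1\neq0\}$, and $\la(g):=1/\int_0^1\|f\|_0dx\leq C$. Define
\[
\mathcal Bg=\theta(g)\la(g)\,\mathcal Ag+(1-\theta(g))M,
\]
with $\mathcal Bg=M$ if $\CN(g)>3K$.

Let $\mathcal C$ be the set of narrowly continuous $g\geq0$ with total mass one such that
\[
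\int_0^1\|g\|_{k+1}dx\leq a_k,\qquad \sup_x\|g\|_k\leq b_k\qquad\text{for all integers }k\geq k_1 .
\]
Choose $k_1$ large, then $a_k$ large using \eqref{ex2}, and then $b_k$ large using \eqref{ex2} and \eqref{ex1} with $\eta$ small. In this way $M\in\mathcal C$ and $\mathcal B\mathcal C\subset\mathcal C$.

The set $\mathcal C$ is convex and closed for the bounded Lipschitz norm, taken uniformly in $x$. Convergence in $\mathcal C$ implies convergence of all moments, narrow convergence of $Q_+(g,g)$, and locally uniform convergence of $\nu[g]$. With \eqref{ex1}, this shows that $\mathcal B$ is continuous. The equation and \eqref{ex1} give $\|f(x)-f(x')\|_0\leq C\eta+C|x-x'|/\eta$, so $\mathcal B\mathcal C$ is relatively compact. Schauder's theorem yields a fixed point $g$. Since $\CN(M)<K$, we must have $\theta(g)>0$, and so $\CN(g)<3K$.

\emph{Step 2. Regularity.} By Duhamel's formula and \eqref{ex1},
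\begin{equation}\label{ex3}
g(x)\leq C\big(M+\CM_0^\tau+\CM_1^\tau\big)+\frac C\eta\int_0^1Q_+(g,g)(x')\,dx'+r_\eta(x),\qquad \|r_\eta\|_1\leq C\eta .
\end{equation}
Insert this into one argument of $Q_+(g,g)$. Every Maxwellian is bounded by a multiple of its own gain term. So Lemma \ref{legain} gives $\int_AQ_+(g,g)\leq C\eta^{-1}|A|^{1/N}+C\eta$ for $|A|\leq1$. Optimizing in $\eta$ and using \eqref{ex3} once more, we get $\int_Ag(x)\leq C|A|^{1/(4N)}$. Thus $g(x)$ is a function and $\int g\log_+^2g\leq C$. With the moment bounds this gives \eqref{class}. Duhamel's formula gives absolute continuity in $x$.

\emph{Step 3. Removing $\theta$ and $\la$.} With $b=\theta\la$, the fixed point solves
\[
\ep v_1\pa_xg=b\,Q(g,g)+\nu[g]\big((1-\theta)M-(1-b)g\big),
\]
and its inflow is $bj_i\CM_i^\tau+(1-\theta)M$. The mass balance reads
\[
(1-b)\Big(\ep(j_0+j_1)+\iint\nu[g]\,g\Big)=(1-\theta)\Big(\ep|M|_0+\iint\nu[g]\,M\Big).
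\]
If $\theta=1$, then $b=1$ and $g$ is the required steady state.

Suppose that $\theta<1$. Then $b<1$, $\CN(g)>2K$ and $\tau=0$. Put $M'=(1-\theta)M/(1-b)$ and $\beta(r)=r\log r-r+1$. At each wall the emitted value of $g/M'$ is $b\bar r+1-b$, where $\bar r$ is the mean of the incident values with respect to $|v_1|M$. By convexity, the flux of $M'\beta(g/M')$ leaving each wall is at most the flux arriving at it. We multiply the equation by $\log(g/M')$, which is justified as in Lemma \ref{lewall}, and obtain
\[
\iint\nu[g]\,(g-M')\log\frac g{M'}\leq0 .
\]
So $g=M'$, and $M'=M$ by the mass constraint. This contradicts $\CN(g)>2K$.
\end{proof}

\begin{proof}[Proof of existence in Theorem \ref{thm1}]
Let $g_\ep$ be given by Proposition \ref{prex}. Suppose that $\CN(g_\ep)>K$ along a sequence $\ep\to0$. We may assume that $\tau(g_\ep)\to\tau$. The energies are at most $3K$, so Proposition \ref{prlim} gives $\sup_x\|g_\ep-\bar M^\tau\|_2\to0$. Then $\CN(g_\ep)\to\CN(\bar M^\tau)<K$, a contradiction. Hence $\tau(g_\ep)=1$ for all small $\ep$, and $g_\ep$ is a steady state for the given walls. By Proposition \ref{prlim} its energy converges to that of $\bar M$, so \eqref{energy} holds for small $\ep$.
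\end{proof}

\end{document}
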